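\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cZ{\mathcal Z}
\newcommand\cW{\mathcal W}
\newcommand\cG{\mathcal G}
\newcommand\bZ{\overline{\mathcal Z}}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\Homeo{\mathrm{Homeo}}
\renewcommand\phi\varphi

\title[Centralizers of accessible diffeomorphisms]{Centralizers of accessible partially hyperbolic diffeomorphisms in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

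\begin{abstract}
We prove that the $C^0$ closure of the centralizer of any accessible $C^2$ partially hyperbolic diffeomorphism is a Lie group, whose dimension is at most that of the center bundle. There is no assumption of dynamical coherence, bunching, narrow band spectrum or volume preservation. We also show that the smooth centralizer of a smooth accessible diffeomorphism is itself closed in several general situations, one of which is that of a one-dimensional center. As an application, the centralizer rigidity theorem of Damjanovi\'c, Wilkinson and Xu holds near the geodesic flow of every closed negatively curved manifold.
\end{abstract}

\maketitle

In \cite{DWX}, Damjanovi\'c, Wilkinson and Xu found that only two groups, $\Z$ and $\R$, occur up to finite index as centralizers of conservative perturbations of time-$1$ maps of certain geodesic flows. Barthelm\'e and Gogolev \cite{BG} obtained a global version in dimension $3$. For a general partially hyperbolic diffeomorphism a more basic question comes first: do its symmetries form a Lie group? For perturbations of affine $K$-systems, a positive answer is the first conjecture in the program of \cite{DWWX}, where accessibility is singled out as the relevant mechanism.

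Positive answers are known for several classes of accessible systems \cite{DWX2,Wang,WW}. The proofs use a center foliation with smooth holonomies, together with normal forms on the stable and unstable leaves. They therefore need dynamical coherence, center bunching and a pinched or narrow band spectrum. Here we obtain a Lie group from accessibility alone.

Let $M$ be a closed connected manifold. A diffeomorphism $f\colon M\to M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, and a Riemannian metric such that
\[
|Df v^s|<|Df v^c|<|Df v^u|\quad\text{and}\quad |Df v^s|<1<|Df v^u|
\]
for all $x\in M$ and all unit vectors $v^*\in E^*(x)$. It is \emph{accessible} if any two points are joined by an $su$-path, that is, a finite concatenation of arcs in leaves of the stable and unstable foliations $\cW^s$ and $\cW^u$. We write
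\begin{align*}
\cZ^r(f)&:=\{g\in\Diff^r(M)\mid g\circ f=f\circ g\},\\
\cG(f)&:=\{g\in\Homeo(M)\mid g\circ f=f\circ g,\ g(\cW^s)=\cW^s,\ g(\cW^u)=\cW^u\}.
\end{align*}
The group $\cG(f)$ carries the topology of uniform convergence. It is closed in $\Homeo(M)$ and contains $\cZ^1(f)$.

\begin{thmintro}\label{thm_lie}
Let $f$ be an accessible $C^2$ partially hyperbolic diffeomorphism. Then $\cG(f)$ is a Lie group and
\[
\dim\cG(f)\le\dim E^c.
\]
Each nontrivial one-parameter subgroup of $\cG(f)$ is generated by a continuous, nowhere vanishing, $Df$-invariant section of $E^c$. In particular, for $1\le r\le\infty$, the closure of $\cZ^r(f)$ in $\Homeo(M)$ is a Lie group acting locally freely on $M$.
\end{thmintro}

It follows that $\cG(f)$ is discrete, and the centralizer is countable, as soon as $f$ has one hyperbolic periodic point or one ergodic measure without zero Lyapunov exponents, or $M$ has nonzero Euler characteristic.

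From here on in this introduction $f$ is $C^\infty$, and $\bZ(f)$ denotes the closure of $\cZ^\infty(f)$ in $\Homeo(M)$. We say that $f$ is \emph{locally accessible} if for every $\eps>0$ there is $\delta>0$ such that any two $\delta$-close points are joined by an $su$-path of total length less than $\eps$. As in \cite{DWX2}, $f$ is \emph{$r$-bunched} if, for some $N\ge1$, the inequalities
\begin{equation}\label{eq_bunching}
\|Df^N|_{E^s}\|\,\|(Df^N|_{E^c})^{-1}\|^r<1,\qquad
\|Df^N|_{E^s}\|\,\|(Df^N|_{E^c})^{-1}\|\,\|Df^N|_{E^c}\|^r<1
\end{equation}
hold at every point, and so do the corresponding inequalities for $f^{-1}$ and $E^u$.

\begin{thmintro}\label{thm_regularity}
Let $f$ be an accessible $C^\infty$ partially hyperbolic diffeomorphism.
\begin{enumerate}
\item Every element of $\bZ(f)$ is uniformly $C^\infty$ along $\cW^s$ and $\cW^u$.
\item If $f$ is $r$-bunched for an integer $r\geq 1$, then $\bZ(f)\subset\Diff^r(M)$.
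\item If $f$ is locally accessible, or is $r$-bunched for every $r$, then $\bZ(f)=\cZ^\infty(f)$. The $C^0$ and $C^\infty$ topologies agree on this Lie group, and its action on $M$ is smooth.
\end{enumerate}
\end{thmintro}

The extra hypotheses disappear when the group is as large as Theorem~\ref{thm_lie} allows. This gives a rigidity statement with no algebraic model in it.

\begin{thmintro}\label{thm_maximal}
Let $f$ be an accessible $C^\infty$ partially hyperbolic diffeomorphism. If $\dim\bZ(f)=\dim E^c$, then the conclusion of Theorem~\ref{thm_regularity}(3) holds, and $E^c$ is a $C^\infty$ bundle, tangent to the orbits of the identity component of $\cZ^\infty(f)$.

In particular, if $\dim E^c=1$, then $\cZ^\infty(f)$ is always a $C^0$-closed Lie group. Either it is discrete, or it contains a smooth flow whose generator spans $E^c$.
\end{thmintro}

Finally we return to the systems studied in \cite{DWX,BG}, now in any dimension. Following \cite{Mar}, a partially hyperbolic diffeomorphism $f$ with $\dim E^c=1$ is a \emph{discretized Anosov flow} if $f(x)=\phi^{h(x)}(x)$, where $\phi^t$ is the unit speed flow along an oriented foliation $\cW^c$ tangent to $E^c$, and $h\colon M\to(0,\infty)$ is continuous. Let $\cZ_c(f)$ be the group of all $g\in\cZ^\infty(f)$ of the form $g(x)=\phi^{\tau(x)}(x)$ with $\tau\colon M\to\R$ continuous.

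\begin{thmintro}\label{thm_daf}
Let $f$ be an accessible $C^\infty$ discretized Anosov flow. Then either $\cZ^\infty(f)$ is discrete and $\{f^n\mid n\in\Z\}$ has finite index in $\cZ_c(f)$, or $f$ is the time-$1$ map of a $C^\infty$ Anosov flow $\psi^t$ and $\cZ_c(f)=\{\psi^t\mid t\in\R\}$.
\end{thmintro}

\begin{thmintro}\label{thm_geodesic}
Let $X$ be a closed negatively curved manifold of dimension at least $3$, and let $t_0\ne0$. Let $f\in\Diff^\infty(T^1X)$ be sufficiently $C^1$-close to the time-$t_0$ map of the geodesic flow. Then either $\cZ^\infty(f)$ is virtually $\{f^n\mid n\in\Z\}$, or $f$ embeds into a $C^\infty$ Anosov flow and $\cZ^\infty(f)$ is virtually $\R$.
\end{thmintro}

\begin{rem}
Theorem~\ref{thm_geodesic} is proved in \cite{DWX} for volume preserving $f$, when the geodesic flow is $2$-bunched or has narrow band spectrum. Wang \cite{Wang} removed the volume. Their results cover surfaces, which we therefore leave out. Question~1 of \cite{DWX} asks about arbitrary Anosov flows, and \cite{BG} addresses it in dimension $3$. Theorem~\ref{thm_daf} answers it in all dimensions for the center-fixing part of the centralizer of an accessible map.
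\end{rem}

\begin{rem}
The bound $\dim G\le\dim E^c$ was proved in \cite{DWWX} for subgroups $G\subset\cZ^1(f)$ that are already known to be Lie groups. For affine maps and for frame flows, the smooth centralizer is a Lie group exactly when the map is ergodic \cite{DWWX2}. Accessibility cannot simply be dropped from Theorem~\ref{thm_lie}, as the product of an Anosov diffeomorphism with the identity of the circle shows.
\end{rem}

\begin{rem}
We do not prove that $\bZ(f)=\cZ^\infty(f)$ for \emph{every} accessible $f$. In particular, Theorem~\ref{thm_regularity} does not contain the statements of \cite{Wang,WW} about the $C^\infty$ centralizer of perturbations of diagonal maps.
\end{rem}

The proofs rest on one observation. If a symmetry is close to the identity, then its displacement, divided by its size, is nearly a bounded orbit of $Df$. A bounded orbit can be transported along stable and unstable leaves in at most one way, and this needs domination but no bunching. Three of the ideas we use are borrowed. Rescaling small transformations into vector fields goes back to Bochner and Montgomery \cite{BM}. Propagation along $su$-paths is used in \cite{KK,Wil}, and for centralizers in \cite{DWX2,Wang}. The gain in high derivatives along a contracted foliation is the mechanism of the bootstrap of de la Llave \cite{dlL}. We do not use the Hilbert--Smith conjecture, a proof of which was recently announced \cite{HS}.

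\section{Proof of Theorem \ref{thm_lie}}\label{sec_lie}

We embed $M$ isometrically in some $\R^D$, so that points and tangent vectors can be subtracted. For $g\in\Homeo(M)$ we put $\|g\|=\sup_x|g(x)-x|$. Note that $\|g^{-1}\|=\|g\|$ and $\|gg'^{-1}\|=\sup_x|g(x)-g'(x)|$. The letter $C$ stands for constants that may change from line to line.

The leaves of $\cW^s$ and $\cW^u$ are uniformly as smooth as $f$ \cite{HPS}. We denote by $d_s$ and $d_u$ the distances inside the leaves. Cover $M$ by finitely many small foliation boxes for each of the two foliations, and fix $\rho>0$ so small that every ball of radius $10\rho$ lies in one box of each cover. A leaf meets a box in countably many plaques, so \emph{a connected subset of a leaf which is contained in a box lies in a single plaque}.

This shows that $\cG(f)$ is closed. Indeed, if $g_n\in\cG(f)$ converge to a homeomorphism $g$, and $\Delta$ is a small disk in a leaf, then $g_n(\Delta)$ lies in a plaque of a fixed box for large $n$. Hence so does $g(\Delta)$, and the same applies to $g^{-1}$. The inclusion $\cZ^1(f)\subset\cG(f)$ holds because a dominated splitting with given dimensions is unique, and $E^s$ and $E^u$ are uniquely integrable.

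A \emph{stable leg} is a pair $(x,y)$ with $y\in\cW^s(x)$ and $d_s(x,y)\le\rho$. Unstable legs are defined in the same way. The legs of each type form a compact subset of $M\times M$, and $f$ sends stable legs to stable legs. The iterates of a stable leg shrink and $\|Df|_{E^s}\|$ is continuous. So for each stable leg $(x,y)$ and each $\kappa>0$,
\begin{equation}\label{eq_contraction}
d_s(f^kx,f^ky)\le C_\kappa e^{\kappa k}\prod_{j=0}^{k-1}\|Df|_{E^s(f^jy)}\|,\qquad k\ge0.
\end{equation}

The first lemma is well known.

\begin{lemma}\label{lem_uniform}
There exists $\ell$ such that any two points of $M$ are joined by $\ell$ consecutive legs.
\end{lemma}

\begin{proof}
Fix $x_0$ and let $A_j$ be the set of points reached from $x_0$ by $j$ consecutive legs, trivial legs being allowed. These sets are compact, increase with $j$, and cover $M$. By Baire's theorem one of them has interior. If $z$ is interior to $A_j$, then every point at distance less than $\rho$ from $z$ inside $\cW^s(z)$ or $\cW^u(z)$ is interior to $A_{j+1}$. By accessibility the interiors of the $A_j$ cover $M$, so $A_j=M$ for some $j$. Take $\ell=2j$.
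\end{proof}

Let $B_n\colon M\to\R^m$ be a uniformly bounded sequence of continuous maps. We call $b$ a \emph{limit value at $x$} if $B_{n_i}(x_i)\to b$ for some $n_i\to\infty$ and $x_i\to x$. We call $(b,b')$ a \emph{limit pair over the leg $(x,y)$} if there are $n_i\to\infty$ and legs $(x_i,y_i)\to(x,y)$, of the same type as $(x,y)$, such that $B_{n_i}(x_i)\to b$ and $B_{n_i}(y_i)\to b'$.

\begin{lemma}\label{lem_equicontinuity}
Suppose that, over each leg, two limit pairs with the same first entry have the same second entry. Then the sequence $(B_n)$ is equicontinuous.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $z_n\to z$ with $|B_n(z_n)-B_n(z)|\ge\eps>0$. Join a fixed point $x_0$ to $z_n$ by legs with vertices $x_0=z_n^0,\dots,z_n^\ell=z_n$. After a further extraction, the types of these legs do not depend on $n$, and for every $i$
\[
z_n^i\to z^i,\qquad B_n(z_n^i)\to b_i,\qquad B_n(z^i)\to b_i'.
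\]
Both $(b_i,b_{i+1})$ and $(b'_i,b'_{i+1})$ are limit pairs over the leg $(z^i,z^{i+1})$. Since $b_0=b_0'$, induction gives $b_\ell=b'_\ell$, a contradiction.
\end{proof}

Let $\pi_x$ be the orthogonal projection of $\R^D$ onto $E^s(x)$, and let $\pi_x^\perp=I-\pi_x$. In general $E^s$ is only H\"older continuous. The next lemma says that it is Lipschitz in the directions in which symmetries move points.

\begin{lemma}\label{lem_angle}
If a homeomorphism $g$ commutes with $f$ and $\|g\|$ is small enough, then $\|\pi_{gx}-\pi_x\|\le C\|g\|$ for all $x\in M$.
\end{lemma}

\begin{proof}
Let $\mathrm{Gr}\to M$ be the bundle of subspaces of $TM$ of dimension $\dim E^s$. Identifying a subspace with its orthogonal projection, we view $\mathrm{Gr}$ as a compact submanifold of $\R^D\times\mathrm{End}(\R^D)$. Since $f$ is $C^2$, the map $F$ induced by $Df^{-1}$ on $\mathrm{Gr}$ is $C^1$. The continuous section $e(x)=(x,\pi_x)$ satisfies $F(e(fx))=e(x)$.

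The vertical tangent space at $e(x)$ is $\mathrm{Hom}(E^s(x),T_xM/E^s(x))$, and $DF^N$ acts on it by $L\mapsto Df^{-N}\circ L\circ Df^N$. By domination we can fix $N$ so that this action has norm at most $1/4$ for all $x$. Then $|DF^N\xi|\le|\xi|/4+C|\xi_M|$ for every $\xi\in T_{e(x)}\mathrm{Gr}$, where $\xi_M$ is the projection of $\xi$ to $T_xM$. As $F^N$ is $C^1$ and $e$ is uniformly continuous, we get
\[
|F^N(e(y'))-F^N(e(y))|\le\tfrac12|e(y')-e(y)|+C|y'-y|
\]
whenever $|y'-y|$ is small enough. We apply this to $y=f^Nx$ and $y'=gy=f^N(gx)$. The number $S=\sup_x|e(gx)-e(x)|$ then satisfies $S\le S/2+C\|g\|$, which proves the lemma.
\end{proof}

Consider now a sequence $g_n\in\cG(f)\setminus\{\id\}$ such that $\eps_n:=\|g_n\|\to0$, and set
\[
v_n(x)=\frac{g_n(x)-x}{\eps_n}.
\]
Thus $\sup|v_n|=1$. In the rest of this section, limit values and limit pairs refer to the sequence $(v_n)$.

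If $x_i\to x$ and $v_{n_i}(x_i)\to v$, then $v\in T_xM$. Since $g_n$ commutes with $f$, we also have $v_{n_i}(f^kx_i)\to Df^kv$ for every $k\in\Z$. Hence $|Df^kv|\le1$ for all $k\in\Z$, so the stable and unstable components of $v$ vanish. In other words, \emph{all limit values lie in $E^c$}.

\begin{lemma}\label{lem_lipschitz}
If $(v,v')$ is a limit pair over a stable leg $(x,y)$, then
\[
|\pi_y^\perp v'-\pi_x^\perp v|\le C\,d_s(x,y),
\]
where $C$ depends only on $f$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the pair is realized by legs $(x_n,y_n)$. We use coordinates $\R^D=E^s(x)\times E^s(x)^\perp$ centered at $x$. For large $n$, the stable plaques of $x_n$ and $g_nx_n$ are given, over the ball of radius $3\rho$ in $E^s(x)$, by the graphs of maps $\alpha_n$ and $\beta_n$ whose $C^2$ norms are uniformly bounded.

The image under $g_n$ of the graph of $\alpha_n$ over the ball of radius $2\rho$ is a connected subset of a leaf. It contains $g_nx_n$ and stays in a foliation box, so it lies in the graph of $\beta_n$. Thus, for $z=(a,\alpha_n(a))$ with $|a|\le2\rho$, we have $g_nz=(a',\beta_n(a'))$ with $|a'-a|\le\eps_n$. Lemma~\ref{lem_angle} gives $\|D\beta_n(a')-D\alpha_n(a)\|\le C\eps_n$. By the $C^2$ bound we may replace $a'$ with $a$. Therefore
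\[
\delta_n:=(\beta_n-\alpha_n)/\eps_n
\]
is uniformly bounded in $C^1$ on the ball of radius $2\rho$. By Taylor's formula,
\[
g_nz-z=\eps_n\,(0,\delta_n(a))+\big(a'-a,\ D\alpha_n(a)(a'-a)\big)+O(\eps_n^2).
\]
The middle term belongs to $E^s(z)$, so $\pi_z^\perp v_n(z)=\pi_z^\perp(0,\delta_n(a))+O(\eps_n)$. The first term on the right is a uniformly Lipschitz function of $a$, because the leaves are uniformly $C^2$. We compare its values at $z=x_n$ and $z=y_n$, and let $n\to\infty$.
\end{proof}

\begin{proposition}\label{prop_field}
A subsequence of $(v_n)$ converges uniformly to a continuous, nowhere vanishing, $Df$-invariant section $V$ of $E^c$.
\end{proposition}

\begin{proof}
Let $(v,v')$ and $(v,v'')$ be limit pairs over a stable leg $(x,y)$, and put $w=v'-v''\in E^c(y)$. For $k\ge0$, the images of both pairs under $Df^k$ are limit pairs over $(f^kx,f^ky)$. The angle between $E^c$ and $E^s$ is bounded below, so Lemma~\ref{lem_lipschitz} yields
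\begin{equation}\label{eq_fast}
|Df^kw|\le C\,|\pi^\perp_{f^ky}Df^kw|\le C\,d_s(f^kx,f^ky).
\end{equation}
By domination there is $\theta<1$ such that $|Df^kw|\ge\theta^{-k}|w|\prod_{j<k}\|Df|_{E^s(f^jy)}\|$. Taking $e^\kappa\theta<1$ in \eqref{eq_contraction}, we see that $w=0$. Unstable legs are treated in the same way, using $f^{-1}$.

By Lemma~\ref{lem_equicontinuity} and the Arzel\`a--Ascoli theorem, a subsequence of $(v_n)$ converges uniformly. The limit $V$ is a continuous invariant section of $E^c$ with $\sup|V|=1$.

Suppose that $V(x)=0$ and that $(x,y)$ is a stable leg. Then $(0,V(y))$ is a limit pair, so Lemma~\ref{lem_lipschitz} gives \eqref{eq_fast} for $w=V(y)$. Hence $V(y)=0$, and the same holds for unstable legs. By accessibility $V$ would vanish identically, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lie}]
By the theorem of Gleason and Yamabe (see \cite{MZ}), a locally compact group is a Lie group if some neighborhood of the identity contains no nontrivial subgroup. We check both hypotheses.

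There are $\eps_0>0$ and $C$ such that
\begin{equation}\label{eq_harnack}
\|g\|\le C\,|gx-x|\qquad\text{for all $x\in M$ and all $g\in\cG(f)$ with $\|g\|\le2\eps_0$.}
\end{equation}
Otherwise we would find a sequence with $\eps_n\to0$ and $\inf|v_n|\to0$, against Proposition~\ref{prop_field}. Let $U=\{g\in\cG(f)\mid\|g\|\le\eps_0\}$ and fix $x_0\in M$. For $g,g'\in U$, inequality \eqref{eq_harnack} applied to $gg'^{-1}$ at the point $g'x_0$ reads
\[
\sup_x|gx-g'x|\le C\,|gx_0-g'x_0|.
\]
So every sequence in $U$ has a subsequence which converges uniformly, together with the sequence of inverses. As $\cG(f)$ is closed, $U$ is compact.

Suppose that there are nontrivial subgroups $H_n$ with $r_n:=\sup_{g\in H_n}\|g\|\to0$. Pick $g_n\in H_n$ with $\|g_n\|\ge2r_n/3$, so that $\|g_n^2\|\le\frac32\|g_n\|$. Along the subsequence given by Proposition~\ref{prop_field},
\[
\frac{g_n^2-\id}{\eps_n}=v_n\circ g_n+v_n\longrightarrow2V
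\]
uniformly. Hence $\|g_n^2\|/\|g_n\|\to2$, a contradiction. Thus $\cG(f)$ is a Lie group.

Let $Y\ne0$ belong to its Lie algebra $\mathfrak g$, and let $\psi^t=\exp(tY)$. We apply Proposition~\ref{prop_field} to $g_n=\psi^{1/n}$. For $t>0$, along the resulting subsequence,
\begin{equation}\label{eq_riemann}
\frac{g_n^{\lfloor nt\rfloor}x-x}{n\eps_n}=\frac1n\sum_{j=0}^{\lfloor nt\rfloor-1}v_n(g_n^jx)\longrightarrow\int_0^tV(\psi^sx)\,ds.
\end{equation}
For small $t$ the integral is nonzero, and $\psi^tx\neq x$ by \eqref{eq_harnack}. It follows that $n\eps_n$ tends to some $c\in(0,\infty)$, and that $\psi^tx-x=\int_0^tcV(\psi^sx)\,ds$. So $\psi^t$ is generated by $V_Y:=cV$, which has the required properties.

Put $V_0=0$. The map $Y\mapsto V_Y$ is clearly homogeneous. To see that it is additive, let $g_n=\exp(Y/n)\exp(Y'/n)$. Then $n(g_n-\id)\to V_Y+V_{Y'}$ uniformly, and $g_n^{\lfloor ns\rfloor}\to\exp(s(Y+Y'))$ uniformly in $s\in[0,1]$. Summing as in \eqref{eq_riemann}, we get $V_{Y+Y'}=V_Y+V_{Y'}$. Therefore, for each $x$,
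\begin{equation}\label{eq_injection}
\mathfrak g\to E^c(x),\qquad Y\mapsto V_Y(x)
\end{equation}
is linear and injective, and $\dim\cG(f)\le\dim E^c$. The last assertion of the theorem holds because a closed subgroup of a Lie group is a Lie group.
\end{proof}

\section{Proofs of Theorems \ref{thm_regularity} and \ref{thm_maximal}}

In this section $f$ is $C^\infty$. We need to show that smooth symmetries which are $C^0$-close to the identity are close to it with their derivatives.

For a smooth map $u\colon M\to\R^m$, let $|u|_{s,k}$ be the supremum of the norms of its covariant derivatives of order at most $k$ along the leaves of $\cW^s$. Define $|u|_{u,k}$ likewise, and let $|u|_k$ be the larger of the two. Since the leaves are uniformly smooth, the usual interpolation inequalities hold:
\begin{equation}\label{eq_interpolation}
|u|_{s,j}\le C\,|u|_0^{1-j/k}\,|u|_{s,k}^{j/k},\qquad 0\le j\le k.
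\end{equation}
Let $\lambda=\max\|Df|_{E^s}\|<1$. The following estimate takes the place of normal forms.

\begin{lemma}\label{lem_linear}
Let $u,R\colon M\to\R^m$ and $A\colon M\to\mathrm{End}(\R^m)$ be smooth maps such that $u=A\cdot(u\circ f)+R$. If $k\geq 1$ and $\lambda^k|A|_0\le1/2$, then
\[
|u|_{s,k}\le C\big(|u|_0+|R|_{s,k}\big),
\]
where $C$ depends only on $f$, $k$, $m$ and a bound for $|A|_{s,k}$.
\end{lemma}

\begin{proof}
Differentiate the equation $k$ times along $\cW^s$. The only term on the right which involves $k$ derivatives of $u$ is $A\cdot\nabla^ku(Df\,\cdot\,,\dots,Df\,\cdot\,)$, and its norm is at most $\frac12|u|_{s,k}$. Hence
\[
|u|_{s,k}\le\tfrac12|u|_{s,k}+C|u|_{s,k-1}+|R|_{s,k}.
\]
By \eqref{eq_interpolation} and Young's inequality, the middle term is at most $\frac14|u|_{s,k}+C|u|_0$. Since $|u|_{s,k}$ is finite, the lemma follows.
\end{proof}

Let $g_n\in\cZ^\infty(f)$ be a sequence with $\|g_n\|\to0$, and put $w_n=g_n-\id\colon M\to\R^D$. We fix a smooth compactly supported map $\bar f\colon\R^D\to\R^D$ which extends $f^{-1}$. Then
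\begin{equation}\label{eq_conjugacy}
g_n=\bar f\circ g_n\circ f.
\end{equation}

\begin{lemma}\label{lem_leafwise}
For every $k$, we have $|w_n|_k\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq_conjugacy} and Taylor's formula, $w_n=A\cdot(w_n\circ f)+R_n$, where $A(x)=D\bar f(fx)$ and
\[
R_n(x)=Q\big(x,w_n(fx)\big)\big[w_n(fx),w_n(fx)\big]
\]
for a fixed smooth family $Q$ of bilinear maps. A derivative of $R_n$ of order at most $k$ along $\cW^s$ is a sum of terms of the following kind: a bounded coefficient times a product of $p\ge2$ derivatives of $w_n$, possibly of order zero, whose orders add up to at most $k$. By \eqref{eq_interpolation}, such a term is at most $C|w_n|_0^{p-1}|w_n|_{s,k}$. For all large $k$, Lemma~\ref{lem_linear} now gives
\[
|w_n|_{s,k}\le C|w_n|_0+C|w_n|_0\,|w_n|_{s,k}.
\]
Since $|w_n|_0\to0$, we get $|w_n|_{s,k}\to0$. The argument for $\cW^u$ is symmetric.
\end{proof}

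To handle the remaining directions, let $P_x$ be the orthogonal projection of $\R^D$ onto $T_xM$. For a smooth map $u\colon M\to\R^m$, set $\partial u(x)=D_xu\circ P_x$. This is again a smooth map from $M$ to a vector space, so the operation can be iterated, and $\partial^ru(x)$ is an $r$-linear map on $\R^D$.

\begin{proposition}\label{prop_smooth}
If $f$ is locally accessible or $r$-bunched, then $|\partial^jw_n|_k\to0$ for all $j\le r$ and all $k$. In particular $g_n\to\id$ in the $C^r$ topology.
\end{proposition}

\begin{proof}
Replacing $f$ with an iterate, we may assume that $N=1$ in \eqref{eq_bunching}. These inequalities always hold for $r=0$, so $r$-bunching implies $j$-bunching for $j\le r$. We can thus argue by induction on $r$. The case $r=0$ is Lemma~\ref{lem_leafwise}. Let $r\ge1$ and assume the conclusion for $j<r$.

Differentiating \eqref{eq_conjugacy} $r$ times gives
\[
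\partial^rg_n(x)=A_n(x)\,\partial^rg_n(fx)+S\big(x,g_n(fx),\dots,\partial^{r-1}g_n(fx)\big),
\]
where $S$ is a smooth map independent of $n$, and
\[
A_n(x)\,b=D\bar f(g_n(fx))\circ b\circ(\partial f(x))^{\otimes r}.
\]
The same formula holds with $\id$ in place of $g_n$. Subtracting the two, we obtain
\begin{equation}\label{eq_top}
\partial^rw_n=A_n\cdot(\partial^rw_n\circ f)+R_n.
\end{equation}
Here $R_n$ is the difference between the values of one fixed smooth map on the $(r-1)$-jets of $g_n$ and of $\id$. By the induction hypothesis, $|R_n|_k\to0$ and $|A_n|_k$ is bounded for each $k$. Put $m_n=|\partial^rw_n|_0$. Lemma~\ref{lem_linear} and its unstable counterpart give, for every $k$,
\begin{equation}\label{eq_top_leafwise}
|\partial^rw_n|_k\le C_k\,m_n+o(1).
\end{equation}
So it is enough to prove that $m_n\to0$.

Suppose instead that, after passing to a subsequence, $m_n\ge c>0$. Let
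\[
u_n=\partial^{r-1}w_n/m_n,\qquad B_n=\partial u_n=\partial^rw_n/m_n.
\]
Then $|u_n|_1\to0$ and $|B_n|_0=1$. By \eqref{eq_top_leafwise}, the $B_n$ are uniformly Lipschitz along $\cW^s$ and $\cW^u$. We claim that $(B_n)$ is equicontinuous. This will finish the proof: a subsequence of $(u_n)$ then converges in $C^1(M)$, necessarily to $0$, which contradicts $|B_n|_0=1$.

If $f$ is locally accessible, the claim is immediate, because $|B_n(x)-B_n(y)|$ is at most a constant times the length of any $su$-path from $x$ to $y$.

Assume now that $f$ is $r$-bunched. We first describe a limit value $b$ of $(B_n)$ at a point $x$. Let $\Pi$ be the nearest point projection onto $M$. For any smooth $u$, the maps $\partial^ru(x)$ and $D^r(u\circ\Pi)(x)\circ P_x^{\otimes r}$ differ by terms which are linear in the derivatives of $u$ of order less than $r$. Since $w_n/m_n\to0$ in $C^{r-1}$, we conclude that $b$ is symmetric and factors through $P_x$ in each variable. Differentiating $g_n=\Pi\circ g_n$ as we did \eqref{eq_conjugacy} gives $b=P_x\circ b$. Thus $b$ is a symmetric $r$-linear map from $T_xM$ to itself. It vanishes as soon as one argument lies in $E^s$ or $E^u$, because $|u_n|_1\to0$.

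If $x_i\to x$ and $B_{n_i}(x_i)\to b$, then \eqref{eq_top} shows that, for every $k\in\Z$,
\[
B_{n_i}(f^kx_i)\longrightarrow f^k_*b:=Df^k\circ b\circ(Df^{-k})^{\otimes r}.
\]
Hence $\|f_*^kb\|$ is bounded for $k\in\Z$. Writing $b=f_*^k(f_*^{-k}b)$, we see that the $E^s$-component of $b$ has norm at most
\[
C\,\|Df^k|_{E^s(f^{-k}x)}\|\,\|(Df^k|_{E^c(f^{-k}x)})^{-1}\|^r.
\]
This tends to $0$ as $k\to\infty$, by the first inequality in \eqref{eq_bunching}. The $E^u$-component vanishes for the same reason. So $b$ takes its values in $E^c$.

Now let $(b,b')$ and $(b,b'')$ be limit pairs over a stable leg $(x,y)$. The Lipschitz bound along $\cW^s$ gives $\|f^k_*b'-f^k_*b''\|\le C\,d_s(f^kx,f^ky)$ for $k\ge0$. By the description of limit values above,
\[
\|b'-b''\|\le C\,\|(Df^k|_{E^c(y)})^{-1}\|\,\|Df^k|_{E^c(y)}\|^r\,d_s(f^kx,f^ky).
\]
The right hand side tends to $0$, by \eqref{eq_contraction} and the second inequality in \eqref{eq_bunching}. Thus $b'=b''$. The same holds over unstable legs, and the claim follows from Lemma~\ref{lem_equicontinuity}.
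\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_regularity}]
Let $h_n\in\cZ^\infty(f)$ converge uniformly to $g\in\bZ(f)$. Then $\|h_nh_m^{-1}\|\to0$ as $n,m\to\infty$. If $f$ is locally accessible or $r$-bunched, Proposition~\ref{prop_smooth} shows that $h_nh_m^{-1}\to\id$ in $C^r$. Fixing one large $m$, we see that $(h_n)$ is bounded in $C^r$. Therefore
\[
h_n-h_m=(h_nh_m^{-1}-\id)\circ h_m
\]
tends to $0$ in $C^r$. So $g$ is $C^r$ and $h_n\to g$ in $C^r$. The same is true of $g^{-1}$, which proves (2).

Part (1) follows in the same way from Lemma~\ref{lem_leafwise}, with the norms $|\cdot|_k$ in place of the $C^r$ norm, since the $h_m$ preserve both foliations.

Under the hypotheses of (3) the argument applies to every $r$. So $\bZ(f)=\cZ^\infty(f)$, and uniform convergence in this group implies $C^\infty$ convergence. It is a Lie group by Theorem~\ref{thm_lie}. Finally, a continuous action of a Lie group by $C^\infty$ diffeomorphisms is a $C^\infty$ action \cite[Chapter~V]{MZ}.
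\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_maximal}]
Suppose that $\dim\bZ(f)=\dim E^c$. By \eqref{eq_injection}, a basis of the Lie algebra of $\bZ(f)$ gives a continuous $Df$-invariant frame of $E^c$. Hence $\|Df^k|_{E^c}\|$ is bounded uniformly in $k\in\Z$, and $f$ is $r$-bunched for every $r$. So Theorem~\ref{thm_regularity}(3) applies. The action is smooth, so the frame is smooth, and it spans the tangent spaces to the orbits.

If $\dim E^c=1$, the only other possibility is $\dim\bZ(f)=0$. In that case $\bZ(f)$ is discrete, and so it equals its dense subgroup $\cZ^\infty(f)$.
\end{proof}

\section{Proofs of Theorems \ref{thm_daf} and \ref{thm_geodesic}}

Let $f(x)=\phi^{h(x)}(x)$ be an accessible $C^\infty$ discretized Anosov flow. Let $T$ be the set of continuous functions $\tau\colon M\to\R$ such that $g_\tau\colon x\mapsto\phi^{\tau(x)}(x)$ belongs to $\cZ^\infty(f)$. It is a group for the law $\tau'*\tau=\tau'\circ g_\tau+\tau$. It contains $h$, and $\tau\mapsto g_\tau$ is a homomorphism onto $\cZ_c(f)$.

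\begin{lemma}\label{lem_small}
Let $\tau_n\in T$. If $\tau_n(x_n)\to0$ for some points $x_n$, then $\tau_n\to0$ uniformly. In particular, an element of $T$ which vanishes at one point is zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_uniform}, it suffices to show that $\tau_n(y_n)\to0$ whenever the pairs $(x_n,y_n)$ are legs, say stable ones. Suppose that $|\tau_n(y_n)|\ge\delta>0$ along a subsequence. We may take $\delta$ as small as we like. Sliding $y_n$ towards $x_n$ along a shortest arc in the leaf, we can assume that $|\tau_n(y_n)|=\delta$ and that $|\tau_n|\le\delta$ on the arc from $x_n$ to $y_n$.

The image of this arc under $g_{\tau_n}$ is a connected subset of a stable leaf and stays in a foliation box, so it lies in one plaque. Extract so that $(x_n,y_n)\to(x,y)$ and $\tau_n(y_n)$ is constant. Since $g_{\tau_n}(x_n)\to x$, both $y$ and $\phi^{\pm\delta}(y)$ lie in the stable plaque of $x$. This is impossible for small $\delta$, because the orbits of $\phi^t$ are tangent to $E^c$.

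For the last statement, take a constant sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_daf}]
Fix $x_0\in M$. The group $T$ acts on $\R$ by the homeomorphisms $t\mapsto t+\tau(\phi^tx_0)$, and this action is free by Lemma~\ref{lem_small}. In particular $\tau$ is determined by $\tau(x_0)$. By H\"older's theorem on free actions on the line (see \cite{Navas}), there is an injective homomorphism $\theta\colon T\to\R$ such that $\theta(\tau)<\theta(\tau')$ exactly when $\tau(x_0)<\tau'(x_0)$.

Suppose first that $\cZ^\infty(f)$ is discrete in the $C^0$ topology. If $\theta(T)$ were dense, we could pick $\tau_n\in T$ with $0<n\,\theta(\tau_n)<\theta(h)$. The function $\tau_n$ does not vanish, so it is positive, and
\[
\sum_{j=0}^{n-1}\tau_n(g_{\tau_n}^jx_0)<h(x_0).
\]
Thus $\inf\tau_n\to0$, and $\tau_n\to0$ uniformly by Lemma~\ref{lem_small}. Then $g_{\tau_n}\to\id$, while $g_{\tau_n}\ne\id$ for large $n$. This contradicts discreteness. So $T$ is cyclic, and the powers of $f$ have finite index in $\cZ_c(f)$.

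Suppose now that $\cZ^\infty(f)$ is not discrete. By Theorem~\ref{thm_maximal} it contains a smooth flow $\psi^t$ whose generator spans $E^c$. A smooth line field is uniquely integrable, so $\psi^t$ is a time change of $\phi^t$. That is, $\psi^t=g_{\tau_t}$ with $\tau_t\in T$, and $t\mapsto\tau_t(x_0)$ is onto $\R$. Since elements of $T$ are determined by their value at $x_0$, each of them is one of the $\tau_t$. Hence $\cZ_c(f)=\{\psi^t\mid t\in\R\}$ and, after rescaling time, $f=\psi^1$. The flow is Anosov because its time-$1$ map is partially hyperbolic with the flow direction as center bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_geodesic}]
The time-$t_0$ map of the geodesic flow is accessible \cite{KK}, and accessibility is $C^1$-open when the center is one-dimensional \cite{Didier}. So $f$ is accessible. By \cite[Theorem~7.1]{HPS} (see also \cite{Mar}), $f$ is a discretized Anosov flow, and a homeomorphism close to the identity carries the orbits of the geodesic flow to the leaves of $\cW^c$. In view of Theorem~\ref{thm_daf}, it remains to show that $\cZ_c(f)$ has finite index in $\cZ^\infty(f)$. This step is essentially in \cite{DWX}, and we include the short argument.

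A discretized Anosov flow has a unique invariant center stable foliation and a unique invariant center unstable foliation, and $\cW^c$ is their intersection \cite{Mar}. So every $g\in\cZ^\infty(f)$ preserves $\cW^c$. As $g$ commutes with $f$, it preserves the orientation of the non-compact leaves, and hence of all leaves.

Since $\dim X\ge3$, the universal cover of $T^1X$ is $T^1\widetilde X$, and $\mathrm{Out}(\pi_1(T^1X))=\mathrm{Out}(\pi_1(X))$ is finite \cite[5.4.A]{Gromov}. Thus the elements $g$ which induce the trivial outer automorphism form a finite index subgroup of $\cZ^\infty(f)$. Such a $g$ has a lift $\widetilde g$ which commutes with the deck transformations, and so moves points a bounded distance.

A lifted center leaf is determined by the ordered pair of its endpoints in $\partial\widetilde X$, and $\widetilde g$ preserves this pair. Hence $\widetilde g$ fixes every lifted center leaf. The lifted flow $\widetilde\phi^t$ is a free and proper action of $\R$. Therefore $\widetilde g(x)=\widetilde\phi^{\tau(x)}(x)$ for a unique function $\tau$, which is continuous and invariant under deck transformations. We conclude that $g\in\cZ_c(f)$.
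\end{proof}

\end{document}
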